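\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1:}}{\hfill$\blacksquare$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\Dist}{\widehat{\mathrm{Dist}}}
\newcommand{\ns}[1]{\lVert #1\rVert_{*}}
\newcommand{\nx}[1]{\lVert #1\rVert_{\mathrm{exp}}}
\newcommand{\facing}{\textsc{IsFacing}}
\newcommand{\rootd}{\textsc{RootDistance}}

\title{Evolutionary Trees and Interacting Particle Systems:\\
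Steel's Conjecture for Dependent Sites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Steel's conjecture ties the data needed to recover a phylogeny to a phase transition: if all edges are shorter than a critical length, then sequences of length $O(\log n)$ determine a tree on $n$ leaves. Its proofs treat the sites of a sequence as independent samples. In real molecules the substitution rate at one site depends on other sites. The data are then a single sample from an interacting particle system indexed by the tree.

We prove the conjecture in this setting, with a critical length given by the spectral gap $\gamma$ of the particle system. For every reversible, translation-invariant, finite-range substitution process, $O(\log n)$ consecutive sites suffice when the edge lengths are discretized and less than $g^*=\ln 2/(2\gamma)$. The interactions may be arbitrarily strong, the rates need not be known, and the algorithm runs in polynomial time. A similar bound holds for known site-specific interactions on any graph of polynomial growth, under a log-Sobolev inequality. For the stochastic Ising chain we show that $n^{\Omega(1)}$ sites are necessary above $g^*$. This locates the transition exactly, at every temperature.
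\end{abstract}

\section{Introduction}

In this paper we prove Steel's conjecture for sequences whose sites interact. Under any reversible context-dependent model of substitution, we recover a phylogeny with discretized edges from $O(\log n)$ sites, provided that every edge is shorter than $\ln\sqrt2$ times the relaxation time of the model. The constant $\ln\sqrt 2$ cannot be increased, and it is exact for a family of models with interactions of arbitrary strength. We first review the independent case and the role of site dependence, and then describe the results.

\paragraph{Phylogenetic Background.}
A sequence evolves along the edges of an unknown binary tree. We observe $k$ of its sites at each of the $n$ leaves and wish to recover the tree. Counting trees shows that $k=\Omega(\log n)$ is necessary. For independent sites and edge lengths in a fixed interval, $k=n^{O(1)}$ is sufficient~\cite{ESSW}.

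Steel~\cite{Steel} conjectured that $k=O(\log n)$ is sufficient for the two-state symmetric (CFN) model whenever the edges are short enough for ancestral states to be estimated at every depth. Mossel~\cite{Mossel} proved this for balanced trees and gave a polynomial lower bound for longer edges. Daskalakis, Mossel and Roch~\cite{DMR} proved it for general trees with discretized edge lengths; see also~\cite{MHR,RochSly}. Roch~\cite{Roch} extended the result to every reversible rate matrix, up to the Kesten--Stigum bound $\ln 2/(2\gamma)$, where $-\gamma$ is the second eigenvalue of the matrix. For large alphabets one can sometimes go beyond this bound~\cite{MRS}.

\paragraph{Dependent Sites.}
All of these results assume that the sites are independent. Substitution rates in DNA are known to depend on the neighboring letters, and those in proteins depend on the residues that are close in the folded molecule. Reversible models of both effects are used in practice~\cite{JP,Robinson}. Rigorous work includes the solvable family of B\'erard, Gou\'er\'e and Piau~\cite{BGP}, Falconnet's distance estimators for that family~\cite{Falconnet}, and tests for dependence between characters~\cite{CKT}. It does not locate a threshold for the sequence length.

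Dependence removes two things on which the arguments for independent sites rest. The first is the second eigenvector of the rate matrix, which is what one averages over the leaves to estimate an ancestor. A particle system need not have any local eigenfunction. The second is the supply of independent samples. Information spreads along the sequence as it moves down the tree. The depth of the tree and the length of the sequence are both of order $\log n$, so we cannot cut the sequence into many independent blocks.

\paragraph{Our Results.}
We show that the Kesten--Stigum bound survives, with the spectral gap of the infinite particle system in place of the second eigenvalue. The main step is a substitute for the eigenvector. We construct functions $F_t$ that run the dynamics backward, in the sense that $P_sF_t=F_{t-s}$, and that grow only at a rate close to $\gamma$. Spectral calculus gives such functions in $L^2$. We show that they can be taken bounded and quasi-local, uniformly over all sequences. Averaging them over the leaves undoes the spreading and gives ancestral estimates with Gaussian concentration across sites.

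We combine these estimates with a short tree-building procedure. Unlike that of~\cite{DMR}, it allows reconstructed subtrees to overlap and never removes one. Finally, we learn the rates from the data with polynomial accuracy and show that this accuracy is enough.

\subsection{Formal Definitions and Main Results}

\paragraph{Trees.}
Let $T$ be an unrooted tree with $n$ labelled leaves and internal degrees $3$. Its edge lengths define a path metric $d$. As in~\cite{DMR}, we work in the \emph{$\Delta$-branch model}: every edge length is a positive multiple of $\Delta$ and is at most $g$.

\paragraph{Substitution Processes.}
Let $A$ be a finite alphabet, with a connected graph on $A$ listing the permitted substitutions. The sites are the vertices of a graph $\Lambda$ with graph distance $\dist$. For $x\in A^\Lambda$, let $x^{i,a}$ be $x$ with the letter at $i$ replaced by $a$.

\begin{definition}[Substitution Process]
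A \emph{substitution process} of range $r$ has generator
\[
Lh(x)=\sum_{i\in\Lambda}\sum_{a\ne x_i}c_i(x,a)\bigl(h(x^{i,a})-h(x)\bigr)
\]
and is reversible with respect to a probability measure $\pi$. The rate $c_i(x,a)$ depends only on the letters within distance $r$ of $i$, and it is positive exactly when $x_i\to a$ is permitted.

The process is \emph{$B$-regular} if $r\le B$, all positive rates lie in $[e^{-B},e^B]$, and every ball of radius $R$ contains at most $B(1+R)^B$ sites.

It is \emph{context-dependent} if $\Lambda=\Z$, the rates are translation invariant, and they satisfy detailed balance for a Hamiltonian $\sum_iU(x_i,\dots,x_{i+r})$. In that case $\pi$ is the unique Gibbs measure.
\end{definition}

Write $P_t=e^{tL}$ and $\ecal(h)=-\pi(hLh)$. A function is \emph{local} if it depends on finitely many sites. Its \emph{Rayleigh quotient} is $\ecal(h)/\mathrm{Var}_\pi(h)$. The \emph{spectral gap} is the infimum of this quotient over nonconstant local functions. It is positive for every context-dependent process (see Section~\ref{sec:dynamics}).

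To generate the data, root $T$ anywhere, draw the root sequence from $\pi$, and run the process independently along the edges. By reversibility the choice of root is immaterial. We write $X_v$ for the sequence at $v$.

\paragraph{Phylogenetic Reconstruction Problem.}
In the context-dependent case we observe $k$ consecutive sites at every leaf, and the other sites are hidden.

\begin{theorem}[Main Result]\label{thm:main}
Let $L$ be a context-dependent process with spectral gap $\gamma$, and let
\[
0<\Delta\le g<g^*:=\frac{\ln2}{2\gamma}.
\]
There are a constant $C$ and a polynomial-time algorithm that recovers the topology of any tree in the $\Delta$-branch model from $k=\lceil C\log n\rceil$ sites, with probability tending to $1$ uniformly in the tree.

The algorithm is not given the rates. Besides the data, it uses only the alphabet with its permitted substitutions, the numbers $\gamma g$ and $\gamma\Delta$, and an integer $B$, which can be any sufficiently large integer. The constant $C$ depends only on these inputs.
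\end{theorem}

Range $r=0$ is the case treated in~\cite{DMR,Roch}. The second result drops translation invariance and the linear order of the sites.

\begin{theorem}[General Interaction Graphs]\label{thm:graph}
Let $L$ be a known $B$-regular process on a graph with $k$ sites, all of which are observed. Assume the following:
\begin{itemize}
\item \textup{[Log-Sobolev]} $\mathrm{Ent}_\pi(h^2)\le B\,\ecal(h)$ for all $h$.
\item \textup{[Slow Modes]} For at least $k/B$ sites $b$, some function of the letters within distance $B$ of $b$ has Rayleigh quotient at most $\gamma$.
\end{itemize}
Let $0<\Delta\le g<\ln2/(2\gamma)$. There is $C=C(A,B,\gamma,g,\Delta)$ such that, if $k\ge C\log n$, the topology of any tree in the $\Delta$-branch model can be recovered with probability tending to $1$. The running time is polynomial in $n$ and $|A|^k$, and so is polynomial in $n$ when $k=O(\log n)$.
\end{theorem}

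The contact graph of a molecule folded in three dimensions has polynomial growth, since only $O(R^3)$ residues fit in a ball of radius $R$. The log-Sobolev inequality holds under Dobrushin-type conditions~\cite{SZ,Marton}.

For the lower bound, consider the \emph{stochastic Ising chain} at inverse temperature $\beta\ge0$. Here $A=\{\pm1\}$, and each site is resampled at rate $1$ from its conditional law under the nearest-neighbor Ising measure on $\Z$. The spectral gap is $1-\tanh2\beta$~\cite{Glauber}.

\begin{theorem}[Exact Threshold for the Ising Chain]\label{thm:lower}
For the stochastic Ising chain, let
\[
g>g^*=\frac{\ln 2}{2(1-\tanh2\beta)},
\]
and let $n\ge 4$ be a power of $2$. Any method that recovers every tree with all edge lengths $g$ with probability at least $3/4$ requires $k\ge\frac1{32}(n/4)^{g/g^*-1}$, even if $\beta$ is known.
\end{theorem}

Thus the sequence length for the Ising chain is $\Theta(\log n)$ below $g^*$ and $n^{\Omega(1)}$ above it. In equilibrium a site flips at rate $\frac12(1-\tanh2\beta\tanh\beta)$. A critical edge therefore carries $e^{2\beta}\ln2/4$ substitutions per site. This is $e^{2\beta}$ times the critical value for independent sites, so here the interaction makes longer edges tolerable.

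We retain the discretization hypothesis of~\cite{DMR}, and we use reversibility throughout. We do not claim that $g^*$ is the exact threshold for every process, since this already fails for some independent-site models~\cite{MRS}.

\subsection{Organization of the Paper}

The algorithm has a statistical part and a combinatorial part. Section~\ref{sec:dynamics} collects estimates on the dynamics. Sections~\ref{sec:ancestral} and~\ref{sec:distance} use them to estimate ancestral sequences and distances. Sections~\ref{sec:tests} and~\ref{sec:algorithm} give the local tests and the algorithm. We prove Theorem~\ref{thm:graph} in Section~\ref{sec:known}, Theorem~\ref{thm:main} in Section~\ref{sec:unknown}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

\subsection{Notation}

Until Section~\ref{sec:lower} we rescale time so that $\gamma=1$, and we round $g$ down to a multiple of $\Delta$. Thus $\Delta\le g<\ln\sqrt2$. Put $\zeta=\Delta/7$ and $J=\lceil2\log_2n\rceil$. Fix $\eta>0$ so small that
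\begin{equation}\label{eq:eta}
\eta\le\zeta/24\qquad\text{and}\qquad e^{2\lambda g}<2,\quad\text{where }\lambda=1+6\eta.
\end{equation}
Note that $\eta$ does not depend on $B$. The positive constants $c,C$ may change from line to line. They depend only on $A,B,g,\Delta$ and on parameters that we indicate. We assume that $n$ is large.

\section{Properties of the Dynamics}\label{sec:dynamics}

In this section $L$ is $B$-regular and satisfies a log-Sobolev inequality with constant at most $C$. For a context-dependent process this inequality always holds, with a constant depending only on $A$ and $B$~\cite{Zeg,SZ,Cesi}. (It is usually stated for the heat-bath Dirichlet form, which is comparable to ours.)

Let $\delta_ih$ be the largest change in $h$ caused by changing site $i$. We use three standard facts.
\begin{itemize}
\item {[Finite Energy]} By detailed balance, every letter has conditional probability at least $c$ given the other sites. So every configuration on $V$ sites has probability at least $e^{-CV}$.
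\item {[Finite Speed]} Coordinatewise, $\delta(P_th)\le e^{t\Gamma}\delta h$. Here $\Gamma$ is a nonnegative matrix with entries at most $C$ that vanish when $\dist(i,j)>r$ \cite[Theorem~I.3.9]{Liggett}.
\item {[Hypercontractivity]} The spectral gap is at least $c$. Moreover $\|P_th\|_p\le\|h\|_2$ for $p\ge2$ and $t\ge C\log p$~\cite{Gross}.
\end{itemize}

\paragraph{Observables.}
Fix a set $I$ of $m$ sites. An \emph{observable} is a continuous map $H=(H_b)_{b\in I}:A^\Lambda\to\R^I$. It is \emph{centered} if $\pi H_b=0$ for all $b$. The semigroup acts on each coordinate. Let $\|H\|_p=\max_b\|H_b\|_{L^p(\pi)}$, and measure locality by
\[
\ns H=\sup_{b,i}\,(1+\dist(i,b))^{B+1}\,\delta_iH_b,\qquad
\nx H=\sup_{b,i}\,e^{\dist(i,b)}\,\delta_iH_b .
\]
By polynomial growth, $\sum_i(1+\dist(i,b))^{-B-1}\le C$. Hence $H_b$ has oscillation at most $C\ns H$, and $\|H\|_\infty\le C\ns H$ if $H$ is centered. Finite speed gives a constant $M$ such that
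\begin{equation}\label{eq:speed}
\ns{P_tH}\le e^{Mt}\ns H,\qquad \nx{P_tH}\le e^{Mt}\nx H .
\end{equation}
Two more bounds follow directly from the definitions. First,
\begin{equation}\label{eq:freeze}
\text{freezing the sites at distance $>R$ from $b$ changes $H_b$ by at most }Ce^{-R/2}\nx H .
\end{equation}
Second, for $R\ge1$,
\begin{equation}\label{eq:interp}
\|H\|_\infty\le u\ \text{ and }\ \nx H\le e^Ru\quad\Longrightarrow\quad\ns H\le CR^{B+1}u .
\end{equation}

The next lemma turns $L^2$ bounds into uniform ones. The argument goes back to Holley and Stroock~\cite{HS}; see also~\cite{SZ,LS}.

\begin{lemma}[Smoothing]\label{lem:smooth}
There is a constant $a$ with the following property. If $R\ge2$, $\|H\|_2\le u$ and $\nx H\le e^Ru$, then
\[
\ns{P_sH}\le C(R+s)^{B+1}u\qquad\text{for all }s\ge a\log R .
\]
\end{lemma}
\begin{proof}
Let $p=R^B$. Choose $a$ so that hypercontractivity with exponent $p$ applies at time $s_0=a\log R$. Then $G=P_{s_0}H_b$ satisfies $\|G\|_p\le u$. By~\eqref{eq:speed} and~\eqref{eq:freeze}, $G$ is uniformly within $Cu$ of a function $G'$ of the sites within distance $CR$ of $b$. There are at most $Cp$ such sites, so finite energy gives
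\[
\|G'\|_\infty\le (e^{Cp})^{1/p}\|G'\|_p\le Cu .
\]
Thus $\|P_sH\|_\infty\le Cu$ for $s=s_0$, and hence for all larger $s$. Since $\nx{P_sH}\le e^{R+Ms}u$, the claim follows from~\eqref{eq:interp}.
\end{proof}

\paragraph{Concentration.}
Call a random vector $Z\in\R^I$ \emph{$\sigma$-subgaussian} if $\E e^{\langle\alpha,Z\rangle}\le e^{\sigma^2|\alpha|^2/2}$ for all $\alpha$, where $|\cdot|$ is the Euclidean norm. Averaging over a Gaussian $\alpha$ gives $\E e^{|Z|^2/(4\sigma^2)}\le2^{m/2}$. Hence $|Z|\le C\sigma\sqrt m$ except with probability $e^{-m}$. Bounds like part (b) below appear in~\cite{CCR}.

\begin{lemma}[Gaussian Concentration]\label{lem:gauss}
Let $H$ be an observable.
\begin{enumerate}
\item[(a)] If $X\sim\pi$, then $H(X)-\pi H$ is $C\ns H$-subgaussian.
\item[(b)] If $(X_s)$ is the process started at any $x$ and $t\le t_0$, then $H(X_t)-P_tH(x)$ is $C(t_0)\ns H$-subgaussian.
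\end{enumerate}
\end{lemma}
\begin{proof}
Assume $\ns H=1$ and put $h=\langle\alpha,H\rangle$. The matrix $(\delta_iH_b)$ has row and column sums at most $C$. By Schur's test,
\begin{equation}\label{eq:schur}
\sum_i(\delta_ih)^2\le C|\alpha|^2,\qquad \sup_i\delta_ih\le C\max_b|\alpha_b| .
\end{equation}

(a) By reversibility, $\ecal(e^{h/2})\le C\sum_i(\delta_ih)^2\,\pi(e^h)$. The log-Sobolev inequality then gives $\mathrm{Ent}_\pi(e^h)\le C|\alpha|^2\pi(e^h)$, and Herbst's argument applies.

(b) A coordinate with $|\alpha_b|>1$ contributes at most $C|\alpha_b|\le C\alpha_b^2$ to the exponent, deterministically. So assume that all $|\alpha_b|\le1$. By~\eqref{eq:speed}, the function $h_s=P_{t-s}h$ also satisfies~\eqref{eq:schur}. Writing $\nabla=h_s(X_s^{i,a})-h_s(X_s)$, we get
\[
\frac{d}{ds}\E e^{h_s(X_s)}=\E\Bigl[e^{h_s(X_s)}\sum_{i,a}c_i(X_s,a)\bigl(e^\nabla-1-\nabla\bigr)\Bigr]\le C|\alpha|^2\,\E e^{h_s(X_s)} .
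\]
Integrate over $0\le s\le t$.
\end{proof}

The \emph{autocorrelation} of $H$ is $\rho_H(t)=m^{-1}\sum_b\pi(H_b\,P_tH_b)$. By the spectral theorem it is nonincreasing in $t$.

\begin{lemma}[Empirical Correlations]\label{lem:corr}
Let $\ns H+\|H\|_\infty\le K$ and $\eps>0$. For any vertices $v,v'$ of $T$,
\[
\bigl|m^{-1}\langle H(X_v),H(X_{v'})\rangle-\rho_H(d(v,v'))\bigr|\le\eps
\]
except with probability $Ce^{-cm}$, where $c,C$ also depend on $K$ and $\eps$.
\end{lemma}
\begin{proof}
Write $\approx$ for equality up to any prescribed small multiple of $m$, outside an event of probability $Ce^{-cm}$. Subtracting $\pi H$ produces only linear terms, which are covered by Lemma~\ref{lem:gauss}(a). So assume that $H$ is centered. Let $t=d(v,v')$ and fix a large constant $D$.

If $t\le D$, then
\[
\langle H(X_v),H(X_{v'})\rangle\approx\langle H(X_v),P_tH(X_v)\rangle\approx m\rho_H(t).
\]
The first step is Lemma~\ref{lem:gauss}(b), given $X_v$. The second is Lemma~\ref{lem:gauss}(a) for the observable $(H_bP_tH_b)_b$.

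If $t>D$, let $z$ be the point of the path from $v$ to $v'$ at distance $D$ from $v'$. The same two steps give
\[
\langle H(X_v),H(X_{v'})\rangle\approx\langle H(X_v),P_DH(X_z)\rangle,\qquad |P_DH(X_z)|^2\approx m\rho_H(2D).
\]
The spectral gap gives $\rho_H(s)\le CK^2e^{-cs}$. By Cauchy--Schwarz, both terms in the statement are less than $\eps/2$ in absolute value once $D$ is large.
\end{proof}

\section{Reconstruction of Ancestral Sequences}\label{sec:ancestral}

\paragraph{Running the Dynamics Backward.}
Let $L$ be as in Section~\ref{sec:dynamics}. Call an observable $\Phi$ \emph{slow} if every $\Phi_b$ depends only on the sites within distance $B$ of $b$ and has mean $0$, variance $1$ and Rayleigh quotient at most $1+2\eta$. By finite energy, $\nx\Phi\le C$.

The operator $P_\Delta$ is self-adjoint with spectrum in $[0,1]$. We remove the fast part of the spectrum with a polynomial that vanishes to high order at $0$, and then divide by powers of $P_\Delta$. Let
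\[
x_0=e^{-(1+5\eta)\Delta},\qquad x_1=e^{-(1+4\eta)\Delta},\qquad x_2=e^{-(1+3\eta)\Delta}.
\]
Fix a smooth $\psi:[0,1]\to[0,1]$ that equals $0$ on $[0,x_1]$ and $1$ on $[x_2,1]$. Let $N=\lceil2gJ/(\Delta(x_1-x_0))\rceil$, which is $O(\log n)$. For integers $0\le j\le(x_1-x_0)N$, define
\[
q_j(x)=x^{-j}\sum_{l=0}^N\psi(l/N)\binom Nlx^l(1-x)^{N-l}.
\]
Only terms with $l>x_1N>j$ are nonzero, so $q_j$ is a polynomial of degree at most $N$. The polynomial $q_0$ is the Bernstein polynomial of $\psi$.

\begin{lemma}[Smoothness of the Filter]\label{lem:filter}
For every integer $K\ge0$, $\|q_j\|_{C^K[0,1]}\le C_Ke^{\lambda\Delta j}$.
\end{lemma}
\begin{proof}
Comparing binomial coefficients gives
\[
q_j(x)=\sum_{l=j}^N\psi_j(l/N)\binom{N-j}{l-j}x^{l-j}(1-x)^{N-l},\qquad
\psi_j(y)=\psi(y)\prod_{i=0}^{j-1}\frac{1-i/N}{y-i/N}.
\]
On the support of $\psi$ all denominators are at least $x_0$. Hence $\|\psi_j\|_{C^K}\le C_K(1+j)^Kx_0^{-j}\le C_Ke^{\lambda\Delta j}$. The $K$-th derivative of $q_j$ is $(N-j)\cdots(N-j-K+1)$ times an average of $K$-th differences of $\psi_j$ with step $1/N$. Each such difference is at most $N^{-K}\|\psi_j^{(K)}\|_\infty$.
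\end{proof}

\begin{proposition}[Backward Solutions]\label{prop:backward}
Let $\Phi$ be slow. For $t=j\Delta\le gJ$, put $F_t=q_j(P_\Delta)\Phi$. Then:
\begin{enumerate}
\item \textup{[Consistency]} $P_sF_t=F_{t-s}$ for multiples $s\le t$ of $\Delta$.
\item \textup{[Locality]} $\ns{F_t}\le Ce^{\lambda t}$ and $\nx{F_t}\le n^C$.
\item \textup{[Signal]} $\rho_{F_0}(s)-\rho_{F_0}(s+\Delta)\ge c$ for $0\le s\le11g$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part 1 is the identity $xq_{j+1}=q_j$.

For part 2, let $p$ be a polynomial of degree at most $R$, where $R\ge 2$, with $|p|\le u$ on $[0,1]$. Expanding in Chebyshev polynomials shows that the absolute values of its coefficients sum to at most $C^Ru$. Therefore
\[
\|p(P_\Delta)\Phi\|_2\le u,\qquad\nx{p(P_\Delta)\Phi}\le e^{C_1R}u
\]
for a constant $C_1\ge1$. Taking $p=q_j$ gives $\nx{F_t}\le n^C$. For general $p$ and integer $\sigma$, Lemma~\ref{lem:smooth} gives
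\begin{equation}\label{eq:poly}
\ns{P_\Delta^\sigma\,p(P_\Delta)\Phi}\le C(R+\sigma)^{B+1}u\qquad\text{if }\sigma\Delta\ge a\log(C_1R).
\end{equation}

We now split $q_j$ into pieces to which~\eqref{eq:poly} applies. Choose an integer constant $\kappa$ such that $\kappa i\Delta\ge a\log(C_1(2^i+\kappa))$ for all $i\ge1$. Then choose $K$ such that $2^K\ge2^{B+2}e^{\lambda\Delta\kappa}$. Let $i_*=\lceil\log_2N\rceil$. For large $n$ we have $j+\kappa(i_*+1)\le(x_1-x_0)N$, so all the polynomials below are defined.

Jackson's theorem~\cite{DL} states that a function $q\in C^K[0,1]$ is uniformly within $C_KR^{-K}\|q\|_{C^K}$ of a polynomial of degree at most $R$. By Lemma~\ref{lem:filter}, for $0\le i\le i_*$ there is a polynomial $p_i$ of degree at most $2^i$ with
\[
\sup_{[0,1]}\bigl|p_i-q_{j+\kappa(i+1)}\bigr|\le C2^{-iK}e^{\lambda\Delta(j+\kappa i)}\le C2^{-i(B+2)}e^{\lambda t}.
\]
We may take $p_{i_*}=q_{j+\kappa(i_*+1)}$. Telescoping gives
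\[
q_j=x^\kappa p_0+\sum_{i=1}^{i_*}x^{\kappa i}\bigl(x^\kappa p_i-p_{i-1}\bigr).
\]
The polynomial $x^\kappa p_i-p_{i-1}$ has degree at most $2^i+\kappa$. It is bounded by $C2^{-i(B+2)}e^{\lambda t}$ on $[0,1]$, because $x^\kappa q_{j+\kappa(i+1)}=q_{j+\kappa i}$. By~\eqref{eq:poly}, the $i$-th term contributes at most $C2^{-i}e^{\lambda t}$ to $\ns{F_t}$. The term $x^\kappa p_0$ has bounded degree and contributes at most $Ce^{\lambda t}$ by~\eqref{eq:speed}. Summing proves part 2.

For part 3, let $\mu_b$ be the spectral measure of $\Phi_b$ for $-L$. It is a probability measure on $[c,\infty)$ with mean at most $1+2\eta$. By Markov's inequality it gives mass at least $\eta/2$ to $[c,1+3\eta]$. For $\xi$ in that interval and $n$ large we have $q_0(e^{-\Delta\xi})\ge1/2$, since $q_0\to\psi$ uniformly. Hence
\[
\rho_{F_0}(s)-\rho_{F_0}(s+\Delta)=\frac1m\sum_b\int q_0(e^{-\Delta\xi})^2e^{-s\xi}(1-e^{-\Delta\xi})\,\mu_b(d\xi)\ge c .
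\]
\end{proof}

\paragraph{The Working Model.}
From now on $L$, $P_t$ and $\pi$ refer to the true process. The algorithm uses a \emph{working model} $\hat L$, with semigroup $\hat P_t$ and stationary law $\hat\pi$, together with an observable $\Phi$ that is slow for $\hat L$. We let $F_t$ be the observables of Proposition~\ref{prop:backward} for $\hat L$. We write $\hat\rho$ and $\rho$ for the autocorrelations of $F_0$ under $\hat L$ and $L$.

\begin{definition}[Calibration]\label{def:calib}
The working model is \emph{calibrated} if every $F_t$ is centered under $\pi$ and
\begin{align}
\ns{P_sF_t-F_{t-s}}&\le n^{-\zeta/2}e^{\lambda(t-s)}&&\text{for multiples $s\le t\le gJ$ of $\Delta$},\label{eq:cal1}\\
|\rho(s)-\hat\rho(s)|&\le n^{-\zeta/2}&&\text{for }s\le11g+\Delta.\label{eq:cal2}
\end{align}
\end{definition}
The choice $\hat L=L$ is always calibrated.

\paragraph{General Trees.}
The algorithm sees $T$ through rooted subtrees that may skip vertices. The \emph{branches} at a vertex $v$ are the components of $T-v$.

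\begin{definition}[Probe]
A leaf $\ell$ is a \emph{probe} with root $\ell$ and \emph{shadow} $\{\ell\}$. Let $v$ be an internal vertex. Let $S_1,S_2$ be probes whose shadows lie in two different branches at $v$ and whose roots are within distance $g$ of $v$. Then $S=(v;S_1,S_2)$ is a probe with root $v$ and children $S_1,S_2$. Its shadow $K(S)$ consists of $v$ and those two branches. Two probes \emph{face} each other if their shadows are disjoint.
\end{definition}

A shadow is one of the two sides of an edge at the root. A probe is a rooted binary tree whose edges are edge-disjoint paths of $T$. Each of its nodes $u$ is the root of a \emph{subprobe}. The \emph{level} $\lev(u)$ is the number of probe edges between $u$ and the root.

For a probe $S$ with root $v$, our estimator is
\begin{equation}\label{eq:Y}
Y_S=\sum_{\ell}2^{-\lev(\ell)}F_{d(v,\ell)}(X_\ell)\in\R^I ,
\end{equation}
where the sum is over the leaves of $S$ of level at most $J$. For independent sites, with $F_t$ a rescaled eigenvector, this is the weighted majority of~\cite{EKPS,MP}, whose exponential moments were bounded in~\cite{PR}.

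\begin{proposition}[Accuracy of $Y_S$]\label{prop:anc}
Suppose that the working model is calibrated. Then
\[
Y_S=F_0(X_v)+Z_S+R_S,
\]
where every coordinate of $R_S$ is $O(n^{-\zeta/2})$. Conditionally on $X_v$ and on all sequences outside $K(S)$, the vector $Z_S$ is $C$-subgaussian.
\end{proposition}
\begin{proof}
For a node $u$ of $S$, let
\[
G_u=\sum_{\ell\text{ below }u}2^{-\lev(\ell)}P_{d(u,\ell)}F_{d(v,\ell)},
\]
again over leaves of level at most $J$. The weights in this sum add up to at most $2^{-\lev(u)}$, and $d(v,u)\le g\,\lev(u)$. By~\eqref{eq:cal1} and Proposition~\ref{prop:backward},
\[
\ns{G_u}\le C(e^{\lambda g}/2)^{\lev(u)} .
\]
If $u$ is internal, then $G_u$ is the sum of $P_{d(u,u')}G_{u'}$ over its children $u'$. Therefore
\[
Z_S:=Y_S-G_v(X_v)=\sum_{(u,u')}\bigl[G_{u'}(X_{u'})-P_{d(u,u')}G_{u'}(X_u)\bigr],
\]
where the sum is over the edges of $S$, directed away from $v$.

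Reveal the sequences from the root down. By Lemma~\ref{lem:gauss}(b), each term is $C\ns{G_{u'}}$-subgaussian given the past. Variance proxies add along a martingale, so $Z_S$ has variance proxy at most
\[
C\sum_{i\ge1}2^i(e^{\lambda g}/2)^{2i}=C\sum_{i\ge1}(e^{2\lambda g}/2)^i\le C
\]
by~\eqref{eq:eta}. This is the step that needs $g<g^*$.

The omitted leaves have total weight at most $n2^{-J}\le1/n$. By~\eqref{eq:cal1} with $s=t$, the remainder $R_S=(G_v-F_0)(X_v)$ is $O(n^{-\zeta/2})$ in every coordinate.
\end{proof}

\section{Distance Estimation}\label{sec:distance}

\begin{definition}[Distance Estimator]
Given probes $S,S'$, choose $s\in\{\Delta,2\Delta,\dots,11g+\Delta\}$ so that $\hat\rho(s)$ is closest to $m^{-1}\langle Y_S,Y_{S'}\rangle$. Set $\Dist(S,S')=s$ if $s\le11g$, and $\Dist(S,S')=\infty$ otherwise.

Let $v,v'$ be the roots. We say that $\Dist(S,S')$ is \emph{correct} if it equals $d(v,v')$ when $d(v,v')\le11g$, and $\infty$ otherwise.
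\end{definition}

\begin{proposition}[Accuracy of $\Dist$]\label{prop:dist}
Fix a calibrated working model and two probes that face each other. Then $\Dist(S,S')$ is correct except with probability $Ce^{-cm}$.
\end{proposition}
\begin{proof}
Use $\approx$ as in the proof of Lemma~\ref{lem:corr}. By Proposition~\ref{prop:anc}, $|Y_S|$ and $|Y_{S'}|$ are at most $C\sqrt m$ except with probability $2e^{-m}$. The vector $Y_{S'}$ is determined by sequences outside $K(S)$, so $\langle Z_S,Y_{S'}\rangle\approx0$. Likewise $\langle F_0(X_v),Z_{S'}\rangle\approx0$. With Lemma~\ref{lem:corr}, this gives
\[
\langle Y_S,Y_{S'}\rangle\approx\langle F_0(X_v),F_0(X_{v'})\rangle\approx m\,\rho(d(v,v')).
\]
By Proposition~\ref{prop:backward}, consecutive grid values of $\hat\rho$ differ by at least $c$. The claim follows from~\eqref{eq:cal2} and the monotonicity of $\rho$.
\end{proof}

We make no claim about $\Dist$ on probes that do not face each other.

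\section{Local Tests}\label{sec:tests}

We now decide whether two probes face each other, using only the guarantee above. Comparing several pairs of descendants, at least one of which must be reliable, is an idea from the ``multiple test'' of~\cite{DMR}. Here it must also work for probes that overlap.

Let $S,S'$ have roots $v,v'$. For subprobes $Z$ of $S$ and $Z'$ of $S'$, with roots $z,z'$, put
\[
\val(Z,Z')=d(z,z')-d(v,z)-d(v',z').
\]
By the triangle inequality, $\val(Z,Z')\le d(v,v')$.

\begin{lemma}[Facing Subprobes]\label{lem:sub}
Suppose that $S$ and $S'$ are not the same leaf.
\begin{enumerate}
\item Some facing pair of subprobes of level at most $1$ has $\val=d(v,v')$.
\item Suppose that $v\ne v'$ and that $S,S'$ do not face each other. Then either they share a leaf of level at most $2$ in both, or some facing pair of subprobes of level at most $2$ has $\val<d(v,v')$.
\end{enumerate}
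\end{lemma}
\begin{proof}
1. If $v=v'$, take one child of each probe, in different branches. Otherwise let $Z=S$ if $v'\notin K(S)$, and let $Z$ be a child of $S$ whose branch does not contain $v'$ if $v'\in K(S)$. Define $Z'$ symmetrically. Then $K(Z)$ avoids the branch at $v$ that contains $v'$, and $K(Z')$ avoids the branch at $v'$ that contains $v$. So the shadows are disjoint, and the path between the roots passes through $v$ and $v'$.

2. If $v'\notin K(S)$ and $v\notin K(S')$, then $S$ and $S'$ face each other by the argument just given. So we may assume $v'\in K(S)$. Let $W$ be the child of $S$ in the branch $\mathcal B$ at $v$ that contains $v'$, and let $Z'$ be as in part 1. Both $K(W)$ and $K(Z')$ lie in $\mathcal B$. If we root $T$ at $v$, each of them is the set of descendants of its root. There are three cases.
\begin{itemize}
\item The two shadows are disjoint. Keep $W$ and $Z'$.
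\item One root is a strict descendant of the other. Replace the upper probe by its child whose branch does not contain the lower root.
\item The roots coincide. Either both probes are the same leaf, or we replace them by children in different branches.
\end{itemize}
Unless there is a shared leaf, we obtain a facing pair of level at most $2$ whose roots $z,z'$ lie in $\mathcal B$. The path between them avoids $v$, so
\[
d(z,z')<d(z,v)+d(v,z')\le d(z,v)+d(v,v')+d(v',z').
\]
\end{proof}

The algorithm stores the two edge lengths at every internal node of a probe. It therefore knows $d(v,z)$ and $d(v',z')$.

\medskip
\noindent\fbox{\begin{minipage}{0.97\textwidth}\small
\textbf{Routine} $\facing(S,S')$
\begin{itemize}
\item {[Shared Leaf]} Reject if some leaf has level at most $2$ in both $S$ and $S'$.
\item {[Multiple Test]} For all subprobes $Z,Z'$ of level at most $2$, compute $\Dist(Z,Z')-d(v,z)-d(v',z')$.
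\item If these numbers are all equal and lie in $(0,7g]$, accept and return their value. Otherwise reject.
\end{itemize}
\textbf{Routine} $\rootd(S,S')$
\begin{itemize}
\item Run $\facing(Z,Z')$ for all subprobes $Z,Z'$ of level at most $1$.
\item Return the largest $\val(Z,Z')$ among the accepted pairs, or $\infty$ if there is none.
\end{itemize}
\end{minipage}}
\medskip

\begin{proposition}[Correctness of the Tests]\label{prop:tests}
Suppose that $\Dist$ is correct on every facing pair on which it is called. Then the following hold, whatever it returns on other pairs.
\begin{enumerate}
\item $\facing$ accepts if and only if $S,S'$ face each other and $d(v,v')\le7g$. In that case it returns $d(v,v')$.
\item If $S,S'$ are not the same leaf, then $\rootd$ returns $d(v,v')$ when $d(v,v')\le g$, and a value greater than $g$ otherwise.
\end{enumerate}
\end{proposition}
\begin{proof}
1. If $S,S'$ face each other, then so do all pairs of subprobes, and all have $\val=d(v,v')$. When $d(v,v')\le7g$, the distances involved are at most $11g$ and the routine accepts. When $d(v,v')>7g$, the pair $(S,S')$ itself causes rejection.

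Now suppose that $S,S'$ do not face each other and pass the first step. If $\Dist$ returns $\infty$ on any pair, the routine rejects. Otherwise the computed number equals $\val$ on every facing pair. By Lemma~\ref{lem:sub}, either one of these numbers is $0$ (if $v=v'$) or two of them differ (if $v\ne v'$). In both cases the routine rejects.

2. If $d(v,v')\le5g$, the pair from Lemma~\ref{lem:sub}(1) is accepted, so the output is $d(v,v')$. If $d(v,v')>5g$, every pair has $\val\ge d(v,v')-4g>g$.
\end{proof}

\section{Reconstruction Algorithm}\label{sec:algorithm}

\paragraph{Description.}
The algorithm keeps a pool of probes, with at most one for each shadow. Two probes in the pool are merged at the vertex singled out by a third. A merge may skip vertices whose side branches have not yet been discovered. This does no harm, because the two probes stay in the pool and can be merged again elsewhere.

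\medskip
\noindent\fbox{\begin{minipage}{0.97\textwidth}\small
\textbf{Algorithm} \textsc{Probe Growing}
\begin{enumerate}
\item {[Initialization]} The pool consists of the $n$ leaves.
\item {[Growth]} Scan the ordered triples $(S_1,S_2,S_3)$ of the pool in a fixed order.
\begin{itemize}
\item Skip the triple unless $\facing$ accepts all three pairs, with values $d_{12},d_{13},d_{23}$.
\item Put $t_1=(d_{12}+d_{13}-d_{23})/2$ and $t_2=d_{12}-t_1$. Skip the triple unless $t_1,t_2\le g$.
\item Form the candidate $S$ with children $S_1,S_2$ at distances $t_1,t_2$.
\item Skip the triple if some $S'$ in the pool has $\rootd(S,S')=0$ and is accepted by $\facing(S',S_3)$. Otherwise add $S$ to the pool and restart the scan.
\end{itemize}
\item {[Termination]} When a scan adds nothing, identify probes at $\rootd$ zero. Join two of the resulting vertices $u,v$ if $d(u,v)\le g$ and no third vertex $z$ has $d(u,z)+d(z,v)=d(u,v)$.
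\end{enumerate}
The algorithm aborts if the pool exceeds $4n$ probes or if some $t_i$ is not a positive multiple of $\Delta$.
\end{minipage}}
\medskip

\paragraph{Implementation.}
There are $O(n^5)$ calls to $\Dist$. In the setting of Theorem~\ref{thm:graph}, $F_t$ and $\hat\rho$ are computed with matrices of size $|A|^k$.

On $\Z$, the function $F_{t,b}$ depends on infinitely many sites and must be truncated. It is a combination of the functions $\hat P_{j\Delta}\Phi_b$, $j\le N$, with coefficients of total size $n^C$. Replace $\hat L$ by the process that updates only the sites within distance $W$ of $b$. By Duhamel's formula and~\eqref{eq:speed}, this changes $F_{t,b}$ by at most $n^Ce^{-W/2}$. This is at most $1/n$ for a suitable $W=O(\log n)$.

We take $I$ to be the set of observed sites at distance more than $W+B$ from both ends, so that $m=k-O(\log n)$. The truncated functions depend only on observed sites, and they are computed with matrices of size $|A|^{O(\log n)}=n^{O(1)}$. The same method computes $\hat\rho$. The weights in~\eqref{eq:Y} sum to at most $1$, so the truncation error and any rounding error are absorbed in the term $R_S$ of Proposition~\ref{prop:anc}.

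\section{Analysis I: Known Rates}\label{sec:known}

The \emph{ideal run} is the run in which $\facing$ always gives the answer described in Proposition~\ref{prop:tests}. It is determined by $T$ and its edge lengths.

\begin{proposition}[The Ideal Run]\label{prop:ideal}
The ideal run does not abort, and it outputs $T$.
\end{proposition}
\begin{proof}
Suppose that $S_1,S_2,S_3$ face each other in pairs, with roots $v_1,v_2,v_3$. The paths from $v_1$ to $v_2$ and to $v_3$ both leave $K(S_1)$ through the same edge. So the median $v$ of the three roots lies outside $K(S_1)$, and likewise outside the other two shadows. Thus $v$ is internal, the three shadows lie in its three branches, and $t_i=d(v,v_i)$. The candidate $S$ is therefore a probe with root $v$, and its shadow omits the branch containing $v_3$.

A probe $S'$ has the same shadow as $S$ if and only if it has root $v$ and faces $S_3$. Since $d(v,v_3)\le7g$, the algorithm tests exactly this. So it adds $S$ if and only if $K(S)$ is new. There are at most $n+3(n-2)$ shadows, so the run does not abort.

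Now root $T$ at a leaf $o$. We claim that, at termination, the set of descendants of every vertex $v\ne o$ is the shadow of a probe in the pool. If not, take a counterexample $v$ at the largest graph distance from $o$. It is internal, and its two children have such probes $S_1,S_2$. Choose $S_3$ as follows.
\begin{itemize}
\item If the parent of $v$ is $o$, take the leaf $o$.
\item If the sibling of $v$ is a leaf, take that leaf.
\item Otherwise take the probe of a child of the sibling. It exists because that child is deeper than $v$.
\end{itemize}
The three probes face each other, their roots are within distance $4g$ of each other, and their median is $v$. The last scan would have added the missing shadow, which is a contradiction.

Thus every vertex of $T$ is the root of a probe in the pool. By Proposition~\ref{prop:tests}(2), the last step recovers the vertices and all distances up to $g$. It therefore recovers the edges.
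\end{proof}

As in~\cite{DMR}, discretization lets us take a union bound over a deterministic list of estimates.

\begin{proposition}[Following the Ideal Run]\label{prop:follow}
For a fixed calibrated working model, \textsc{Probe Growing} outputs $T$ except with probability $Cn^5e^{-cm}$.
\end{proposition}
\begin{proof}
The calls to $\facing$ in the ideal run involve a deterministic list of $O(n^5)$ pairs of subprobes. By Proposition~\ref{prop:dist}, $\Dist$ is correct on all facing pairs in this list, except with the stated probability. On that event, Proposition~\ref{prop:tests} and induction on the calls show that the actual run is the ideal run.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Take $\hat L=L$. Let $I$ be the set of sites in the [Slow Modes] condition, so that $m\ge k/B$. For $b\in I$, let $\Phi_b$ be a centered, normalized minimizer of the Rayleigh quotient on the ball of radius $B$ around $b$. Then $\Phi$ is slow, and Proposition~\ref{prop:follow} applies.
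\end{proof}

\section{Analysis II: Unknown Rates}\label{sec:unknown}

In this section $L$ is context-dependent with spectral gap $1$, and $\tau$ is the unit shift. We learn $L$ with polynomial accuracy and then show that the resulting working model is calibrated.

For a context-dependent process $L'$, let $\gamma_B(L')$ be the least Rayleigh quotient of a nonzero function of the sites in $[-B,B]$ that has the form $h-\tau h$ with $h$ local. If $f$ is local, then $f-\tau^jf$ has this form, and its quotient tends to that of $f$ as $j\to\infty$. Hence $\gamma_B(L)$ decreases to $1$. In Theorem~\ref{thm:main}, ``sufficiently large'' means that
\[
L\text{ is $B$-regular}\qquad\text{and}\qquad\gamma_B(L)\le1+\eta .
\]

\subsection{Identifiability}

Describe a context-dependent process of range $B$ by the finite vector $\theta$ of the logarithms of its positive rates. Detailed balance is a linear condition on $(\theta,U)$. So these vectors form a linear space $\mathcal V$, and $U$ can be chosen linear in $\theta$. Let $\mathcal K$ be the set of $\theta\in\mathcal V$ with $\|\theta\|_\infty\le B+|\ln\Delta|+1$. It contains the log-rates of $tL$ for all $t\in[\Delta,3g]$.

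The measure $\pi_\theta$ is a Markov chain built from the Perron eigenvectors of a primitive transfer matrix. Consequently,
\begin{equation}\label{eq:words}
\text{the log-probability of a word of length $l$ is smooth in $\theta$, with gradient $O(l)$ on $\mathcal K$.}
\end{equation}

Let $\nu_\theta$ be the law of $(X_0,X_1)$ for the stationary process $L_\theta$, where the indices are times. Let $\nu^w_\theta$ be its marginal on the sites $[-w,w]$. The map $\theta\mapsto\nu_\theta^w$ is continuously differentiable, with derivative at most $e^{Cw}$ on $\mathcal K$. Indeed, Duhamel's formula and~\eqref{eq:speed} control the dependence of the semigroup on $\theta$, while~\eqref{eq:freeze} and~\eqref{eq:words} control that of $\pi_\theta$.

\begin{lemma}[Stable Identifiability]\label{lem:ident}
There are $w_0$ and $C$ such that $|\theta-\theta'|\le C\|\nu^w_\theta-\nu^w_{\theta'}\|_{\mathrm{TV}}$ for all $w\ge w_0$ and $\theta,\theta'\in\mathcal K$.
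\end{lemma}
\begin{proof}
First, $\theta\mapsto\nu_\theta$ is injective. The law $\nu_\theta$ determines $\pi_\theta$ and the self-adjoint operator $e^{L_\theta}$, and hence $L_\theta$.

Next we show that its derivative is injective. Suppose that all $\nu_\theta^w$ have derivative zero in a direction $u\in\mathcal V$. The ratio of the rate of a substitution to that of its reverse is a ratio of word probabilities. So $u$ takes the same value on a substitution and on its reverse, and $\pi_{\theta+su}=\pi_\theta$ for all $s$.

Let $\ecal_\theta$ and $Q_t$ be the Dirichlet form and semigroup of $L_\theta$. The derivative of the Dirichlet form in direction $u$ is a symmetric bilinear form $\ecal'$ with
\[
|\ecal'(f,h)|\le\|u\|_\infty\,\ecal_\theta(f)^{1/2}\ecal_\theta(h)^{1/2}.
\]
By Duhamel's formula, $\int_0^1\ecal'(Q_sf,Q_{1-s}h)\,ds=0$ for local $f,h$. Local functions form a core~\cite[Section~IV.4]{Liggett}, so this extends to the domain of $\ecal_\theta$.

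Restrict to a spectral subspace on which $L_\theta$ is bounded. There $\ecal'$ is given by a bounded operator $V$, and
\[
\int_0^1Q_{1-s}VQ_s\,ds=0 .
\]
Taking the commutator with $L_\theta$ and integrating gives $VQ_1=Q_1V$. So $V$ commutes with every $Q_s$. The display becomes $Q_1V=0$, whence $V=0$. These subspaces are dense in the domain of the form, so $\ecal'=0$. Thus the derivative of $L_\theta f$ vanishes for every local $f$. Taking $f$ to be the indicator of a letter at site $0$ gives $u=0$.

Finally, suppose that the lemma fails. Total variation is nondecreasing in $w$. So for every $w$ there are $\theta_w\ne\theta'_w$ in $\mathcal K$ with
\[
\|\nu^w_{\theta_w}-\nu^w_{\theta'_w}\|_{\mathrm{TV}}\le|\theta_w-\theta_w'|/w .
\]
Pass to a subsequence along which $\theta_w$, $\theta_w'$ and the direction of their difference converge. Distinct limits contradict injectivity. Equal limits contradict injectivity of the derivative.
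\end{proof}

\subsection{Learning the Rates}

A large tree contains many close pairs of leaves, and most of these pairs are far from one another. Mossel and Roch~\cite{MR} used this observation to estimate site-specific rates.

\begin{proposition}[Estimation of $L$]\label{prop:learn}
Suppose $m\ge C\log n$. In polynomial time one can compute a context-dependent process $\hat L$ that belongs to a deterministic set of size $n^C$. With probability $1-o(1)$, its log-rates are within $n^{-\zeta}$ of those of $L$.
\end{proposition}
\begin{proof}
\emph{Step 1: many pairs at one distance.}
At least $n/4$ pairs of leaves are within graph distance $3$. To see this, suppose that $T$ has $p$ cherries, so that $n-2p$ internal vertices are adjacent to exactly one leaf. After the leaves are deleted, these vertices have degree $2$ and lie on $2p-3$ maximal paths. So at least $n-4p$ pairs of them are adjacent. This gives at least $\max(p,n-3p)\ge n/4$ close pairs of leaves.

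For two leaves, compute the fraction of sites in $I$ at which they agree. Its mean is a nonincreasing function $f$ of their distance, namely the sum of the autocorrelations of the indicators of the letters. Each indicator has variance at least $c$ and Rayleigh quotient at most $C$. As in Proposition~\ref{prop:backward}(3), $f(t)-f(t+\Delta)\ge c_0$ for $t\le3g$, with a constant $c_0$ that depends only on the inputs. By Lemma~\ref{lem:corr}, with probability $1-o(1)$ all the fractions are within $c_0/8$ of their means.

On this event, the $\lceil n/4\rceil$ pairs with the highest agreement are at distance at most $3g$. For each of them, the pairs whose agreement is within $c_0/2$ of its own are exactly the pairs at the same distance. Select the largest such class. It consists of all pairs at some distance $t\le3g$, and it has at least $cn$ elements. There are only $O(1)$ possible classes, and they are deterministic.

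\emph{Step 2: the empirical law.}
Let $w=\lceil\log\log n\rceil$. For the pairs in the class, form the empirical law of the two words in a fixed window of $2w+1$ observed sites. Its mean is $\nu_\theta^w$, where $\theta\in\mathcal K$ is the vector of log-rates of $tL$.

If the paths joining two pairs are at distance at least $R$, then events depending on the two pairs have covariance at most $e^{-R}$, by the Markov property and the spectral gap. Any pair has at most $C2^{R/\Delta}$ pairs of the class closer than $R$. Taking $R=(\Delta/2)\log_2n$, each empirical frequency has variance at most
\[
C\bigl(2^{R/\Delta}/n+e^{-R}\bigr)\le Cn^{-\Delta/2}.
\]
There are $(\log n)^C$ frequencies. By Chebyshev's inequality, all of them are within $n^{-\Delta/6}$ of their means with probability $1-o(1)$.

Choose $\hat\theta$ in a $1/n$-net of $\mathcal K$ so that $\nu_{\hat\theta}^w$ is closest to the empirical law. These laws can be computed to accuracy $1/n$ as in Section~\ref{sec:algorithm}. By Lemma~\ref{lem:ident},
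\[
|\hat\theta-\theta|\le(\log n)^Cn^{-\Delta/6}\le n^{-\zeta}.
\]

\emph{Step 3: the time scale.}
We have $\gamma_B(L_\theta)\in[t,(1+\eta)t]$, and $\eta t<\Delta/3$ by~\eqref{eq:eta}. The function $\theta\mapsto\gamma_B(L_\theta)$ is uniformly continuous on $\mathcal K$. So $t$ is the multiple of $\Delta$ nearest to $\gamma_B(L_{\hat\theta})$. Output $\hat L=L_{\hat\theta}/t$.
\end{proof}

\subsection{Proof of the Main Theorem}

Let $\hat L$ have log-rates within $n^{-\zeta}$ of those of $L$. It is $(B+1)$-regular, so Section~\ref{sec:dynamics} and Proposition~\ref{prop:backward} apply to it with uniform constants. For large $n$ we have $\gamma_B(\hat L)\le1+2\eta$. Let $\varphi=h-\tau h$ be a normalized minimizer, chosen by a fixed rule, and let $\Phi_b$ be its translate to $b$. Then $\Phi$ is slow for $\hat L$.

Errors in the working model are amplified when the dynamics is run backward. An error in the mean could be amplified by $e^{\lambda t}$, which is too much. Our use of differences of translates rules out such errors. All other errors decay at rate at least $1$, so their net amplification is only $e^{6\eta t}$.

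\begin{proposition}[Calibration of the Estimate]\label{prop:calib}
The working model $(\hat L,\Phi)$ is calibrated.
\end{proposition}
\begin{proof}
Both semigroups commute with $\tau$. So every function obtained from $\varphi$ by applying them has the form $f-\tau f$, and is centered under $\pi$. In particular $F_t$ is centered.

We need a uniform decay estimate. Suppose that $H$ is centered, $\|H\|_\infty\le u$ and $\nx H\le e^Ru$, with $R\ge2$. Then
\begin{equation}\label{eq:decay}
\ns{P_sH}\le R^Ce^{-s}u\qquad\text{for }0\le s\le R .
\end{equation}
Indeed, put $R'=(M+2)R$ and $s_0=a\log R'$. For $s\le s_0$, the bound follows from~\eqref{eq:speed} and~\eqref{eq:interp}, since $e^{s_0}\le R^C$. For $s>s_0$, put $u'=e^{-(s-s_0)}u$. The spectral gap gives $\|P_{s-s_0}H\|_2\le u'$, and~\eqref{eq:speed} gives $\nx{P_{s-s_0}H}\le e^{R'}u'$. Now apply Lemma~\ref{lem:smooth} for time $s_0$.

Next, $\|(L-\hat L)G\|_\infty\le Cn^{-\zeta}\ns G$ for every observable $G$. By Duhamel's formula,
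\begin{equation}\label{eq:duhamel}
\|(P_s-\hat P_s)G\|_\infty\le Cn^{-\zeta}\ns G\qquad\text{for }s\le11g+\Delta .
\end{equation}
For multiples $s\le t\le gJ$ of $\Delta$, telescoping gives
\[
P_sF_t-F_{t-s}=\sum_{j=0}^{s/\Delta-1}P_{j\Delta}D_j,\qquad D_j=(P_\Delta-\hat P_\Delta)F_{t-s+(j+1)\Delta}.
\]
Each $D_j$ is centered. By Proposition~\ref{prop:backward} and~\eqref{eq:duhamel},
\[
\|D_j\|_\infty\le Cn^{-\zeta}e^{\lambda(t-s+j\Delta)},\qquad\nx{D_j}\le n^C .
\]
Applying~\eqref{eq:decay} with $R=C\log n$ yields
\[
\ns{P_sF_t-F_{t-s}}\le(\log n)^C\,n^{-\zeta}\,e^{6\eta gJ}\,e^{\lambda(t-s)} .
\]
Since $g<\ln\sqrt2$, we have $e^{6\eta gJ}\le Cn^{6\eta}\le Cn^{\zeta/4}$. This proves~\eqref{eq:cal1}.

For~\eqref{eq:cal2}, replacing $P_s$ by $\hat P_s$ in the definition of $\rho(s)$ costs $O(n^{-\zeta})$, by~\eqref{eq:duhamel}. The function $F_{0,b}\,\hat P_sF_{0,b}$ is bounded. By~\eqref{eq:freeze}, it is within $1/n$ of a function of $O(\log n)$ consecutive sites. By~\eqref{eq:words}, replacing $\pi$ by $\hat\pi$ therefore costs $O(n^{-\zeta}\log n)$.
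\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute $\hat L$ by Proposition~\ref{prop:learn} and run \textsc{Probe Growing} with the working model $(\hat L,\Phi)$.

The estimate $\hat L$ depends on the data, but it lies in a deterministic set of size $n^C$. By Proposition~\ref{prop:calib}, every member of this set that is within $n^{-\zeta}$ of $L$ gives a calibrated working model. By Proposition~\ref{prop:follow} and a union bound, the algorithm succeeds with all of these models simultaneously, except with probability $n^Ce^{-cm}$. Since $m=k-O(\log n)$, this is $o(1)$ when $k$ is a large enough multiple of $\log n$. The running time was bounded in Section~\ref{sec:algorithm} and Proposition~\ref{prop:learn}.
\end{proof}

\section{Tightness of the Threshold}\label{sec:lower}

We use the following bound of Evans, Kenyon, Peres and Schulman~\cite{EKPS}. Consider the CFN model on a finite tree with arbitrary edge lengths. The mutual information between the root and the leaves is at most the sum of the squared correlations between the root and the individual leaves.

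The overall argument follows~\cite{Mossel}. To reduce to the CFN model we reveal the dual graph of the dynamics, in the spirit of information percolation~\cite{LSinfo}.

\medskip
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\gamma=1-\tanh2\beta$. Site $i$ flips at rate
\[
\tfrac12-\tfrac14(1-\gamma)\,x_i(x_{i-1}+x_{i+1}).
\]
So the process can be built from two independent mechanisms. A site copies each of its two neighbors at rate $(1-\gamma)/2$, and it flips spontaneously at rate $\gamma/2$.

Consider a complete binary tree of height $h$ with edge lengths $g$, root sequence $X$ and observed data $D$. Let $\mathcal A$ be the record of all copying events, which is independent of $X$. Given $\mathcal A$, each of the $k2^h$ observed letters traces back along a lineage to one site of the root. Lineages that meet stay together, so they form disjoint trees, one for each root site that is reached. The spontaneous flips act independently on these trees. On each tree they give a CFN model in which every leaf has correlation $e^{-\gamma gh}$ with the root.

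Given $\mathcal A$, the channel from $X$ to $D$ is thus a product over root sites, and each $X(i)$ is uniform. Mutual information is subadditive over a product channel, even for dependent inputs. The bound of~\cite{EKPS} gives
\[
I(X;D)\le I(X;D\mid\mathcal A)\le k\,2^he^{-2\gamma gh}=:\eps .
\]

Now let $n=2^{h+2}$. Take four such trees, with roots $v_1,\dots,v_4$ and data $D_1,\dots,D_4$. Join the roots by a quartet with edges of length $g$, in two different ways. In either tree, the relative entropy of the law of $(D_1,\dots,D_4)$ with respect to the product of its marginals is
\[
\sum_jI(D_j;D_1,\dots,D_{j-1})\le\sum_jI(D_j;X_{v_j})\le4\eps .
\]
The product of the marginals is the same for both trees. By Pinsker's inequality, the two laws are within total variation distance $2\sqrt{2\eps}$. A method that succeeds with probability $3/4$ on both trees requires this distance to be at least $1/2$, so $\eps\ge1/32$. Since $e^{2\gamma g}=2^{g/g^*}$, this says that $k\ge\frac1{32}(n/4)^{g/g^*-1}$.
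\end{proof}

\section{Conclusion}

Logarithmic reconstruction up to the Kesten--Stigum bound does not depend on the independence of sites. The bound is set by the relaxation time of the sequence as a whole. Several questions remain.
\begin{itemize}
\item Can discretization be removed for interacting sites while keeping both $k=O(\log n)$ and the full range $g<g^*$? Our proof needs the ideal run to be deterministic.
\item What replaces the spectral gap for nonreversible processes, such as the CpG models of~\cite{BGP}? Proposition~\ref{prop:backward} relies on the spectral theorem.
\item Does Theorem~\ref{thm:graph} hold with unknown rates, or on graphs of exponential growth?
\item For which interacting processes, other than the Ising chain, is $g^*$ the exact threshold?
\end{itemize}

\end{document}
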